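# Smooth local rigidity of algebraic actions of Sp(n,1), F₄⁻²⁰ and their lattices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth quasi-affine action of $Sp(n,1)$ ($n\ge2$), of $F_4^{-20}$, or of any lattice in these groups is $C^\infty$ locally rigid. This extends the theorem of Fisher and Margulis to the Kazhdan groups of rank one. The method also gives locally rigid actions on tori of groups without property (T), including Bianchi groups and some cocompact Fuchsian groups. The nonlinear step is the argument by which Crainic and Fernandes proved stability of symplectic leaves.

## 1. Introduction

A smooth action $\rho$ on a closed manifold is *locally rigid* if every smooth action $\rho'$ that is sufficiently $C^\infty$-close to $\rho$ on a compact generating set equals $h\rho h^{-1}$, where $h$ is a smooth diffeomorphism and $h\to\mathrm{id}$ in $C^\infty$ as $\rho'\to\rho$.

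Let $H$ be a connected Lie group and $\Lambda$ a cocompact lattice in it. An action on $H/\Lambda$ is *affine* if each element acts by an automorphism followed by a left translation. A *quasi-affine* action is a skew product over an affine action, defined by a smooth cocycle into the isometry group of a closed Riemannian manifold.

### Previous results

Following work of Hurder, Katok–Lewis–Zimmer, Katok–Spatzier, Margulis–Qian and others, Fisher and Margulis [FM2] proved local rigidity of quasi-affine actions of semisimple groups and their lattices when all simple factors have real rank at least two. They also proved it for isometric actions of all Kazhdan groups [FM1].

The proof of smoothness in [FM2] uses higher rank abelian subgroups, which $Sp(n,1)$ and $F_4^{-20}$ lack. Fisher and Hitchman raise the resulting problem in [FH1, §1.3]. The best results I know are these.

- Fisher and Hitchman [FH1, Theorem 1.5] announced that $C^3$-small perturbations of quasi-affine actions of these groups and their lattices are conjugate to the original action by a *homeomorphism*.
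- Gorodnik, Hitchman and Spatzier [GHS] proved that such a homeomorphism is smooth for affine actions whose linear part is irreducible and which contain a "good pair" of elements. Their method excludes neutral directions and general nilmanifolds.
- A smooth local rigidity theorem of Fisher and Hitchman for a wider class of actions of *cocompact* lattices is reported in [GHS] and described as forthcoming in [FH2]. I know of no written proof.

### Results

Throughout, $G$ is the group of real points of a connected, simply connected semisimple algebraic group, and has no compact factors. Fix a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and put $X=K\backslash G$. We consider lattices $\Gamma<G$ satisfying

$(*)$ $\Gamma$ is cocompact, or $G$ has real rank one and $\dim X\geq3$.

Let $D=G$ or $\Gamma$ act smoothly on a closed manifold $M$ of dimension $d$. Call a smooth $D$-equivariant vector bundle $E$ *standard* if it has a smooth metric and a smooth linear action $\sigma$ of $G$ preserving each fibre, such that the maps
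$$\kappa(\gamma)=\sigma(\gamma)^{-1}\circ\gamma\qquad(\gamma\in D)$$
are isometric and commute with $\sigma(G)$. The action is *standard* if $TM$ is standard.

**Theorem A.** *Suppose $G$ has property (T), and $D$ is $G$ or a lattice satisfying $(*)$. Then every standard action of $D$ is locally rigid, and every quasi-affine action of $D$ is standard.*

*In particular, all quasi-affine actions of $Sp(n,1)$ ($n\ge2$), of $F_4^{-20}$, and of all their lattices are locally rigid.*

There is no irreducibility, hyperbolicity or ergodicity assumption. Non-cocompact lattices in groups of rank at least two are not treated here.

For a real finite-dimensional $G$-module $W$ and $\xi\in W$, put $\mathfrak p_\xi=\{Y\in\mathfrak p:Y\xi=0\}$. Say that $W$ *has no walls* if $\mathfrak p_\xi$ has codimension at least two in $\mathfrak p$ for every $\xi\ne0$.

Each $\mathfrak p_\xi$ is a Lie triple system, and an irreducible symmetric space with a totally geodesic hypersurface has constant curvature [CN]. So if no factor of $G$ is locally isomorphic to an $SO(n,1)$, having no walls just means $W^G=0$.

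**Theorem B.** *Let $\Gamma$ satisfy $(*)$; property (T) is not assumed. Let $\sigma:G\to GL_d(\mathbb R)$ have no walls, and suppose $\sigma(\Gamma)\subset GL_d(\mathbb Z)$. The action of $\Gamma$ on $\mathbb T^d$ is locally rigid if and only if $H^1(\Gamma,\mathbb R^d)=0$.*

**Corollary.** *The following actions on $\mathbb T^4$ are locally rigid:*

1. *$SL_2(\mathcal O)$ on $\mathbb C^2/\mathcal O^2$, where $\mathcal O$ is the ring of integers of an imaginary quadratic field;*
2. *the norm-one group of an order $\mathcal O$ in an indefinite quaternion division algebra over $\mathbb Q$, acting on $(\mathcal O\otimes\mathbb R)/\mathcal O$ by left multiplication.*

Indeed, in both cases nonzero elements of $\mathfrak p$ act invertibly, and the central element $-1\in\Gamma$ kills $H^1$. The group in (2) is a cocompact lattice in $SL_2(\mathbb R)$. By contrast, $SL_2(\mathbb Z)$ violates $(*)$, and its action on $\mathbb T^2$ is not locally rigid [Hu].

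We also need the next result, which Fisher and Hitchman left open for non-cocompact lattices [FH2, §§1–2].

**Theorem C.** *Let $\Gamma$ be any lattice in $G=Sp(n,1)$ ($n\ge2$) or $F_4^{-20}$. Then $H^1(\Gamma,\mathcal H\otimes V)=0$ for every unitary $\Gamma$-module $\mathcal H$ and every finite-dimensional $G$-module $V$.*

### Method

Crainic and Fernandes [CF] describe a persistent leaf by an overdetermined equation $c(u)=0$ for a Sobolev section $u$. They solve it in the least squares sense. A Bianchi identity and an invertible Laplacian then force the residual to vanish.

We apply this argument to the graph of a conjugacy (§2). Related criteria are due to Fleming [Fl] and Brunsden [Br]. The difficulty is to verify the hypothesis, since $\Gamma$ acts on Sobolev spaces with exponential growth. The role of ellipticity in [CF] is played here by a geometric fact: for a covector $\xi$, the set of $\gamma$ that strongly expand $\xi$ is coarsely connected (§3).

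### Conventions and quoted facts

The lattice $\Gamma$ is finitely presented, is Zariski dense, and contains an $\mathbb R$-regular element. Fix a finite symmetric generating set $S$. Edges of the Cayley graph join $\gamma$ to $s\gamma$. We use the following.

**(F1)** [FH2, Theorem 1.2] If $G$ has (T) and $D$ is $G$ or a cocompact lattice, then the continuous cohomology $H^1(D,\mathcal H\otimes V)$ vanishes for $\mathcal H$ unitary and $V$ finite-dimensional.

**(F2)** (Superrigidity of Margulis, Corlette and Gromov–Schoen; see [FH2, Theorem 3.7].) If $G$ has (T), every finite-dimensional representation of $\Gamma$ is the product of a representation of $G$ and a commuting representation of $\Gamma$ with bounded image.

**(F3)** [Fu] Let $\gamma_n=s_n\cdots s_1$ be the simple random walk on $\Gamma$. If $V$ is a finite-dimensional $G$-module with $V^G=0$ and $0\ne v\in V$, then $|\gamma_nv|\to\infty$ almost surely. (By Zariski density, each irreducible summand is strongly irreducible and unbounded for $\Gamma$, so Furstenberg's theorem applies.)

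Duals and tensor products of standard bundles are standard. After averaging over the compact form of $G$, we may assume that $\mathfrak k$ acts by skew operators and $\mathfrak p$ by symmetric ones, on modules and on standard bundles. Then $E=E^0\oplus E^1$ orthogonally and invariantly, where $E^0$ is the fixed subbundle of $\sigma$. Moreover
$$E_{\mathbb C}=\bigoplus_i V_i\otimes F_i,\tag{1}$$
where the $V_i$ are distinct irreducible $G$-modules and the $F_i=\mathrm{Hom}_G(V_i,E_{\mathbb C})$ are Hermitian bundles on which $D$ acts isometrically. A standard action preserves the Riemannian volume, because $\det\sigma=1$.

## 2. Stability of fixed points

Choose a finite set $R$ of defining relators, written as words in $S$ and including the words $ss^{-1}$. For a representation $T$ of $\Gamma$ by bounded operators on a Hilbert space $\mathcal E$, consider
$$\mathcal E\xrightarrow{d_0}\mathcal E^S\xrightarrow{d_1}\mathcal E^R,$$
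$$(d_0u)_s=T(s)u-u,\qquad(d_1\eta)_{s_1\cdots s_l}=\sum_jT(s_1\cdots s_{j-1})\eta_{s_j}.$$
The middle cohomology is $H^1(\Gamma,\mathcal E)$.

Call $\mathcal E$ *tight* if $\square=d_0d_0^*+d_1^*d_1$ is invertible. This is equivalent to $H^1(\Gamma,\mathcal E)=0$ together with closedness of $\operatorname{im}d_1$. So tightness is unchanged by passing to an equivalent Hilbert norm.

**Lemma 1.** *Suppose $\mathcal E$ has a sequence of equivalent Hilbert norms for which the $T(s)$ are uniformly bounded, and the corresponding ultraproduct has $H^1=0$. Then $\mathcal E$ is tight.*

*Proof.* Otherwise, using the $n$th norm and its adjoints, choose unit vectors $\eta_n$ with $\|d_0^*\eta_n\|+\|d_1\eta_n\|<1/n$. They define a nonzero cocycle in the ultraproduct that is orthogonal to all coboundaries. ∎

**Proposition 2.** *Let $\mathcal E$ be tight and let $\mathcal W$ be a closed complement of $\mathcal E^\Gamma$. There are $\varepsilon,C>0$ with the following property. Let $\Phi_s$ ($s\in S$) be maps from the ball $B_r\subset\mathcal E$ to $\mathcal E$ such that*

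- *$\Phi_s-T(s)$ is $\varepsilon$-Lipschitz and $\|\Phi_s(0)\|\le\varepsilon r$;*
- *$\Phi_{s_1}\cdots\Phi_{s_l}(u)=u$ for each relator, whenever the left side is defined.*

*Then the $\Phi_s$ have exactly one common fixed point $u$ in $\mathcal W\cap B_r$, and $\|u\|\le C\max_s\|\Phi_s(0)\|$.*

*Proof.* Put $c(u)=(\Phi_s(u)-u)_s=d_0u+N(u)$. Let $P$ be the orthogonal projection onto the closed space $\operatorname{im}d_0$. On $\mathcal W$, the normal equation $d_0^*c(u)=0$ is equivalent to
$$u=-(d_0|_{\mathcal W})^{-1}PN(u).$$
For small $\varepsilon$, the contraction principle gives a unique solution in $\mathcal W\cap B_r$, with the stated bound. Write $c=c(u)$.

Given a relator, put $u_j=\Phi_{s_j}\cdots\Phi_{s_l}(u)$ and $u_{l+1}=u$. These are defined when $\varepsilon$ is small, and
$$u_j-u=T(s_j)(u_{j+1}-u)+c_{s_j}+O(\varepsilon\|u_{j+1}-u\|).$$
Since $u_1=u$, this gives the Bianchi estimate $\|d_1c\|\le C_1\varepsilon\|c\|$. Hence
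$$\|c\|^2\le C_2\langle\square c,c\rangle=C_2\|d_1c\|^2\le C_2C_1^2\varepsilon^2\|c\|^2.$$
For small $\varepsilon$ this forces $c=0$. ∎

## 3. Expanding elements form a connected set

**Lemma 3.** *Assume $(*)$, let $W$ have no walls, and let $L_0\ge1$. There is $L$ with the following property. For every unit vector $\xi\in W$, any $\gamma,\gamma'\in\Gamma$ with $|\gamma\xi|,|\gamma'\xi|\ge L$ are joined by an edge path all of whose vertices $\gamma''$ satisfy $|\gamma''\xi|>L_0$.*

*Proof.* Put $o=K\in X$ and $f(Kg)=\log|g\xi|$. Along a geodesic $K\exp(tY)g$, with $Y\in\mathfrak p$, the function $e^{2f}$ is a positive combination of exponentials in $t$. Thus $f$ is convex. It is $\ell$-Lipschitz with $\ell$ independent of $\xi$, and $f(o)=0$.

On this geodesic, $e^{2f}$ is strictly convex unless $Yg\xi=0$. So if $Kg$ is a critical point, the critical set is $K\exp(\mathfrak p_{g\xi})g$, which has codimension at least two.

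If $\Gamma$ is cocompact, put $X_0=X$. Otherwise, choose $\delta$ such that triangles in $X$ are $\delta$-thin. By [GR] there is a locally finite invariant family of disjoint closed horoballs, at distance more than $\delta$ from $o\Gamma$, such that $\Gamma$ is cocompact on the complement $X_0$ of their interiors.

In both cases, a path in $X_0$ between orbit points is shadowed at uniformly bounded distance by an edge path. So it suffices to join orbit points $x,x'\in\{f\ge\lambda\}$, for large $\lambda$, by a path in $X_0\cap\{f\ge\lambda-\mathrm{const}\}$.

*Cocompact case.* Join $x$ to $x'$ by a path that avoids the critical set. The upward gradient flow of $f$ is complete, and $|\nabla f|$ is nondecreasing along it by convexity. It therefore carries the path into $\{f\ge\lambda\}$. Add the flow lines of $x$ and $x'$.

*Non-cocompact case.* Let $C=\{f\le\lambda-\ell\delta-1\}$, a convex set containing $o$. Call a horoball of the family *bad* if it meets $C$.

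Extend $[o,x]$ to a ray with endpoint $\zeta$. By convexity, $[x,\zeta)$ misses $C$. It also misses every bad horoball. Indeed, suppose it meets a horoball $B$ at $z$, and let $y\in B$. The point $x$ is within $\delta$ of $[o,y]\cup[y,z]$. Since $[y,z]\subset B$, it is within $\delta$ of $[o,y]$. Convexity gives $f(y)\ge\lambda-\ell\delta$, so $B$ is not bad. Define $\zeta'$ from $x'$ in the same way.

We claim that $\Omega=\partial X\setminus\partial_\infty C$ is connected. This is clear if $\partial_\infty C$ has at most one point. Otherwise $C$ contains a complete geodesic $K\exp(tY)g$. Then $f$ is constant on it, so $Yg\xi=0$. In rank one, $\mathfrak p$ lies in the sum of $\mathbb RY$ and the nonzero eigenspaces of $\operatorname{ad}Y$. Hence $\mathfrak pg\xi\perp g\xi$, and $Kg$ is critical. Viewed from $Kg$, the set $\partial_\infty C$ is therefore the unit sphere of $\mathfrak p_{g\xi}$. It has codimension at least two, which proves the claim.

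Distinct horoballs of the family have diameters tending to zero in $X\cup\partial X$. So sequences of distinct bad horoballs accumulate only on $\partial_\infty C$, and their centres form a closed discrete set in $\Omega$. The points $\zeta,\zeta'$ lie in $\Omega$ and are not such centres. Since $\dim\Omega\ge2$, we can join them in $\Omega$ avoiding these centres.

Project this path radially to a large sphere about $o$. Together with the two rays, this gives a path from $x$ to $x'$ that misses $C$ and all bad horoballs. For each of the finitely many horoballs it meets, replace the part between first entry and last exit by a path on the horosphere. The result lies in $X_0\setminus C$. ∎

## 4. Proof of Theorem C

By (F1) we may assume that $\Gamma$ is not cocompact. Restriction to a finite index subgroup is injective on $H^1$, so we may take $\Gamma$ neat. We may also take $(\tau,V)$ complex and irreducible, and $(\pi,\mathcal H)$ separable. A cocycle defines an affine action of $\Gamma$ on $\mathcal E=\mathcal H\otimes V$. We must find a fixed point.

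**Step 1: induction.** This step follows the idea of Shalom's $L^2$-induction [Sh]. Suppose $\Psi:G\to\mathcal E$ is smooth and equivariant for the affine action, and that
$$\omega_\Psi(g)(Y)=\tau(g)^{-1}(Y\Psi)(g),\qquad Y\in\mathfrak g,$$
has square-integrable norm on $\Gamma\backslash G$. Here $Y$ acts as a left-invariant vector field.

Let $\mathcal I$ be the space of maps $\varphi:G\to\mathcal E$ that satisfy $\varphi(\gamma g)=\pi(\gamma)\varphi(g)$ and are square-integrable modulo $\Gamma$. With $(x\varphi)(g)=\tau(x)\varphi(gx)$, it is the $G$-module $\operatorname{Ind}\pi\otimes V$. The formula
$$b(x)(g)=\tau(g)^{-1}\big(\Psi(gx)-\Psi(g)\big)$$
defines a cocycle. Since $\|b(\exp Y)\|\le C|Y|\,\|\omega_\Psi\|_2$ for $|Y|\le1$, it is continuous with values in $\mathcal I$.

By (F1), $b(x)=x\varphi-\varphi$ for some $\varphi$. Then $\Psi-\tau\varphi$ is almost everywhere constant. It is also equivariant, so its value is a fixed point.

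Smooth equivariant maps exist and can be patched by partitions of unity. So it suffices to construct $\Psi$ in each cusp.

Write $G=NAK$ and $a_t=\exp tJ$, where $\mathfrak n=\mathfrak n_1\oplus\mathfrak n_2$ and $\operatorname{ad}J=j$ on $\mathfrak n_j$. A cusp has the form $\Gamma_N\backslash\{na_tk:t>t_0\}$, with $t_0\ge0$ and $\Gamma_N$ cocompact in $N$. Haar measure is $e^{-Qt}dn\,dt\,dk$, with $Q=4n+2$ for $Sp(n,1)$ and $Q=22$ for $F_4^{-20}$. It is enough to achieve $|\omega_\Psi|=O(e^t)$.

**Step 2: weights.** Grade the Lie algebra complex $(\Lambda^\bullet\mathfrak n^*\otimes V,\partial)$ by the eigenvalues $w$ of $J$. Let $\lambda$ be the highest weight of $V$. Let $\alpha$ be the unique simple root of $\mathfrak g_{\mathbb C}$ with $\alpha(J)\ne0$; then $\alpha(J)=1$.

Kostant's theorem [Ko] says that $H^1(\mathfrak n,V)$ is irreducible under the Levi factor, with highest weight $s_\alpha\lambda-\alpha$. So $J$ acts on it by $\lambda(s_\alpha J)-1$. In Bourbaki's coordinates:

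- in type $C_{n+1}$, we have $\alpha=\alpha_2$, $J=e_1+e_2$ and $s_\alpha J=e_1+e_3$;
- in type $F_4$, we have $\alpha=\alpha_4$, $J=2e_1$ and $s_\alpha J=e_1+e_2+e_3+e_4$.

In both cases $s_\alpha J$ is a positive coroot. Hence $H^1(\mathfrak n,V)_w=0$ for $w<-1$. For each such $w$, choose a complement $U_w$ of $\operatorname{im}\partial=\ker\partial$ in $(\mathfrak n^*\otimes V)_w$.

**Step 3: normalization.** We use the weight-by-weight normalization familiar from Bernstein–Gelfand–Gelfand sequences. Take a smooth $\Gamma_N$-equivariant map $f:N\to\mathcal E$, and put $\omega=\tau^{-1}df$. Let $Y_i\in\mathfrak n_{j_i}$ be a basis of $\mathfrak n$. The identity $d(df)=0$ reads
$$\partial\omega_w=-\sum_iY_i^*\wedge Y_i\omega_{w+j_i}.\tag{2}$$

Suppose $u:N\to\mathcal H\otimes V_w$ is smooth and $\pi$-equivariant. Replacing $f$ by $f+\tau u$ adds $\partial u$ to $\omega_w$ and leaves all higher weights unchanged. Working downwards, we arrange that $\omega_w$ takes values in $\mathcal H\otimes U_w$ for every $w<-1$. By cocompactness, $\omega$ is bounded.

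Since $\partial$ is injective on $U_w$, equation (2) and downward induction give
$$\omega=\mathcal D\big((\omega_w)_{w\ge-1}\big)\tag{3}$$
for a left-invariant differential operator $\mathcal D$. The same $\mathcal D$ works for every normalized solution of (2).

**Step 4: smoothing.** For $p=na_t$ with $t\ge0$, define $f^p:N\to\mathcal E$ by
$$f^p(m)=\tau(p)^{-1}f(na_tma_t^{-1}).$$
The form $\omega^p=\tau^{-1}df^p$ has components $\omega^p_w(m)=e^{-wt}\omega_w(na_tma_t^{-1})$. It is normalized, so it satisfies (3). Its components of weight at least $-1$ are bounded by $Ce^t$. Integration by parts shows that the integral of $\omega^p$ against any fixed test function is $O(e^t)$, uniformly in $n$.

Fix $\psi\in C_c^\infty(N)$ with integral one, and set
$$\Psi(na_tk)=\int_N\psi(m)f(na_tma_t^{-1})\,dm.$$
This map is smooth, $\Gamma_N$-equivariant and right $K$-invariant. Also
$$\tau(p)^{-1}\Psi(pn'a_{t'})=\int_N\psi(m)f^p(n'a_{t'}ma_{t'}^{-1})\,dm.$$
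Differentiating at $n'a_{t'}=1$ expresses $\omega_\Psi(p)$ through integrals of $\omega^p$ against fixed test functions. Thus $|\omega_\Psi|=O(e^t)$. ∎

## 5. Sobolev spaces are tight

Let $Z$ be a compact metrizable $\Gamma$-space with a continuous cocycle $a>0$, so that $a(\gamma\gamma',z)=a(\gamma,\gamma'z)a(\gamma',z)$. A *covariant system* over $Z$ is a unitary representation $(\pi,\mathcal H)$ together with a projection-valued measure $A\mapsto1_A$ on $Z$ such that $\pi(\gamma)1_A=1_{\gamma A}\pi(\gamma)$.

For a finite-dimensional $G$-module $(\tau,V)$, define a representation on $\mathcal H\otimes V$ by
$$T_k(\gamma)=\pi(\gamma)\,a(\gamma,\cdot)^k\otimes\tau(\gamma).$$
When $Z$ is an invariant subset of a unit sphere or sphere bundle, with the action on rays, we always take $a(\gamma,[\xi])=|\gamma\xi|/|\xi|$.

**Lemma 4.** *Assume $(*)$. Let $Z$ be the unit sphere of a module with no walls, or the unit sphere bundle of a standard bundle whose fibres have no walls. There is $k_0=k_0(Z,V)$ such that $H^1(\Gamma,T_k)=0$ for all $k\ge k_0$ and all covariant systems over $Z$.*

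The proof is an analytic form of the "pushing up" argument in Bieri–Neumann–Strebel theory.

*Proof.* By compactness, the fibres are isomorphic, with uniformly bounded distortion, to finitely many $G$-modules. So Lemma 3 gives $L$ such that, for each $z$, any two elements with $a(\cdot,z)\ge L$ are joined by an edge path on which $a(\cdot,z)>2$.

Let $L'=L/\min\{a(s,z):s\in S\cup\{1\},\,z\in Z\}$. By (F3) and compactness, there is a finite Borel partition $Z=\bigsqcup_gA_g$, indexed by elements of $\Gamma$, with $a(g,\cdot)\ge L'$ on $A_g$.

Let $c$ be a cocycle. Put $\|c\|=\max_S\|c(s)\|$ and $b(\gamma)=c(\gamma^{-1})$. Then $b(s\gamma)-b(\gamma)=T_k(\gamma)^{-1}c(s^{-1})$. So if $a(\gamma,\cdot)>2$ on $A$,
$$\|1_A(b(s\gamma)-b(\gamma))\|\le2^{-k}\|\tau(\gamma)^{-1}\|\,\|c\|.\tag{4}$$

Set $u=\sum_g1_{A_g}b(g)$ and $c'=c+d_0u$. Covariance and the cocycle identity give
$$c'(s)=\sum_{g,g'}1_{sA_g\cap A_{g'}}\big(b(gs^{-1})-b(g')\big).$$
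On the closure of $sA_g\cap A_{g'}$, both $a(gs^{-1},\cdot)$ and $a(g',\cdot)$ are at least $L$. The condition $a>2$ along a given path is open in $z$. So $sA_g\cap A_{g'}$ splits into finitely many Borel pieces, on each of which one path from $gs^{-1}$ to $g'$ works.

None of these choices depends on $k$ or on the covariant system. By (4), $\|c'\|\le C2^{-k}\|c\|$ with $C$ independent of both. For large $k$ this is at most $\frac12\|c\|$, while $\|u\|\le C_k\|c\|$. Iterating and summing a geometric series shows that $c$ is a coboundary. ∎

For the rest of this section and in §6, suppose that $G$ has (T), that $\Gamma$ satisfies $(*)$, and that $\Gamma$ has a standard action on $M$.

Let $Z$ be the closed upper hemisphere bundle of $\mathbb R\oplus T^*M$. The map $\xi\mapsto[(1,\xi)]$ identifies it with the radial compactification of $T^*M$. On $T^*M$ we have $a(\gamma,\xi)=\langle\gamma\xi\rangle/\langle\xi\rangle$, where $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$.

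**Lemma 5.** *For each $V$ and all large $k$, we have $H^1(\Gamma,T_k)=0$ for every covariant system over this $Z$.*

*Proof.* We may assume $V$ is irreducible. Write $z=[\xi_0+\xi_1]$, with $\xi_0\in\mathbb R\oplus(T^*M)^0$ and $\xi_1\in(T^*M)^1$. Put $q(z)=|\xi_1|/|\xi_0|$. The system splits over the invariant sets $\{q=0\}$, $\{q=\infty\}$ and $\{0<q<\infty\}$.

On the first set $a=1$, so (F1) or Theorem C applies. The second is the sphere bundle $Z_\infty$ of $(T^*M)^1$, whose fibres have no walls, so Lemma 4 applies. We may therefore assume $0<q<\infty$.

Let $\mathcal E_0=\mathcal H\otimes V$ with the action $T_0$. This action extends to
$$\mathcal E_{\rm loc}=\prod_{j\in\mathbb Z}1_{\{2^j\le q<2^{j+1}\}}\mathcal E_0,$$
because each $(q\circ\gamma)/q$ is bounded above and below. Consider the submodules
$$\mathcal E_k=\{u:\langle q\rangle^ku\in\mathcal E_0\},\qquad\dot{\mathcal E}_k=\{u:q^ku\in\mathcal E_0\}.$$
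Then $\mathcal E_k=\mathcal E_0\cap\dot{\mathcal E}_k$. Since $|\gamma\xi_0|=|\xi_0|$,
$$a(\gamma,z)=\frac{\langle q(\gamma z)\rangle}{\langle q(z)\rangle},\qquad a(\gamma,[\xi_1])=\frac{q(\gamma z)}{q(z)}.$$
So multiplication by $\langle q\rangle^k$ identifies $\mathcal E_k$ with $T_k$. Likewise, multiplication by $q^k$ identifies $\dot{\mathcal E}_k$ with the module $T_k$ of the system pushed forward to $Z_\infty$ by $z\mapsto[\xi_1]$.

A cocycle in $\mathcal E_k$ is therefore both $d_0u$ with $u\in\mathcal E_0$ and $d_0v$ with $v\in\dot{\mathcal E}_k$. It suffices to show that the invariant element $w=u-v\in\mathcal E_{\rm loc}$ is zero.

The measure $\mu(A)=\|1_Aw\|^2$ is $\sigma$-finite, and it is finite on $\{q>1\}$. Let $w_i$ be the components of $w$ in an orthonormal basis of $V$. Write $\langle1_Aw_i,w_j\rangle=\int_A\Theta_{ij}\,d\mu$, where $\Theta(z)\ge0$ has trace one. Invariance of $w$ gives, for $t\ge1$,
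$$\mu\{q>t\}=\int1_{\{q(\gamma z)>t\}}\operatorname{tr}\big(\tau(\gamma)\Theta(z)\tau(\gamma)^*\big)\,d\mu(z).$$
Substitute the random walk $\gamma_n$ and take expectations. By (F3), for almost every $z$ the integrand almost surely has lower limit at least one. Fatou's lemma gives $\mu\{q>t\}\ge\mu(Z)$. Letting $t\to\infty$ gives $\mu=0$. ∎

**Proposition 6.** *For every standard bundle $E$, the Sobolev space $H^k(E)$ is tight for all large $k$.*

*Proof.* By (1), it suffices to treat $H^k(F)\otimes V$, where $\Gamma$ acts isometrically on $F$. Let $\pi$ be the unitary representation on $L^2(F)$.

We use the semiclassical calculus on $F$ with scalar symbols [Zw, Chapters 9 and 14; DZ, Appendix E]. Functions $b\in C^\infty(Z)$ are symbols of order zero. The operators $\mathrm{Op}_\hbar(b)$ are bounded on $L^2$ uniformly in $\hbar$. Modulo $O(\hbar)$ in operator norm, $\mathrm{Op}_\hbar$ is a unital $*$-homomorphism, and
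$$\pi(\gamma)^{-1}\mathrm{Op}_\hbar(b)\pi(\gamma)=\mathrm{Op}_\hbar(b\circ\gamma)+O(\hbar).$$
For small $\hbar$, the operator $\Lambda_\hbar=\mathrm{Op}_\hbar(\langle\xi\rangle^k):H^k\to L^2$ is invertible, and
$$\Lambda_\hbar\pi(\gamma)\Lambda_\hbar^{-1}=\pi(\gamma)\mathrm{Op}_\hbar\big(a(\gamma,\cdot)^k\big)+O(\hbar).\tag{5}$$

Take $\hbar_n\to0$, and let $\mathcal H$ be the ultrapower of $L^2(F)$. Then $b\mapsto(\mathrm{Op}_{\hbar_n}(b))_n$ is an equivariant $*$-representation of $C^\infty(Z)$ on $\mathcal H$. It is contractive for the supremum norm, since $C^2-|b|^2$ is the square of a smooth real function whenever $C>\sup|b|$. So it extends to $C(Z)$, and its spectral measure gives a covariant system.

By (5), the ultraproduct of $H^k(F)\otimes V$ for the norms $\|\Lambda_{\hbar_n}\cdot\|_{L^2}$ is the module $T_k$ of this system. Apply Lemmas 5 and 1. ∎

## 6. Invariant sections and connections

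Let $E$ be standard, and let $\Pi$ be the orthogonal projection of $L^2(E)$ onto the $\Gamma$-invariant sections. If $w$ is invariant, then $\int|\sigma(\gamma)w|^2=\int|w|^2$ for all $\gamma$. By (F3) and Fatou's lemma,
$$L^2(E)^\Gamma\subset L^2(E^0).\tag{6}$$

Call a connection on $E$ *adapted* if it is $\Gamma$-invariant and commutes with $\sigma$. By (1), the connections commuting with $\sigma$ form a nonempty affine space. It is preserved by $\Gamma$ and modelled on sections of the standard bundle $T^*M\otimes\mathrm{End}_G(E)$. So Proposition 6 gives adapted connections of class $C^m$ for every finite $m$.

**Lemma 7.** *If $\nabla$ is an adapted $C^1$ connection and $u\in H^1(E)$, then $\nabla\Pi u=\Pi\nabla u$ as distributions.*

*Proof.* This is a version of the Mautner phenomenon. By (1) and Schur's lemma, we may replace $E$ by $V\otimes F$ and $\nabla$ by $1\otimes\nabla^F$.

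Write $T^*M_{\mathbb C}=\bigoplus W_j\otimes F_j$. For $v\in W_j^*$, contracting $\nabla^F$ with $v$ gives a first-order operator $\nabla_v$ from $F$ to $F_j\otimes F$. Consider
$$P_v=\begin{pmatrix}0&\nabla_v^*\\\nabla_v&0\end{pmatrix}\quad\text{on }L^2\big(F\oplus(F_j\otimes F)\big).$$
It is a symmetric first-order operator on a closed manifold, hence essentially self-adjoint. The unitary action $\pi$ on this space satisfies $\pi(\gamma)P_v\pi(\gamma)^{-1}=P_{\gamma v}$.

Let $\Pi_0$ be the projection onto the $\pi$-invariant vectors. By (6), after tensoring with a $G$-module, $\Pi$ is the tensor product of $\Pi_0$ with the projection onto the $G$-fixed vectors of that module.

If $W_j$ is trivial, then $e^{itP_v}$ commutes with $\pi$. So $P_v$ commutes with $\Pi_0$, and the $j$th components of the two sides agree.

Suppose $W_j$ is nontrivial, and let $w$ be $\pi$-invariant. An $\mathbb R$-regular $\gamma\in\Gamma$ contracts some nonzero $v\in W_j^*$. Then $P_{\gamma^nv}\to0$ on smooth sections, so $e^{itP_{\gamma^nv}}\to1$ strongly. Hence
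$$\|e^{itP_v}w-w\|=\|e^{itP_{\gamma^nv}}w-w\|\to0,$$
and $P_vw=0$. The set of $v$ with $P_vw=0$ is a nonzero $\Gamma$-invariant subspace, so it is all of $W_j^*$. Thus $P_v\Pi_0=0$, and by adjointness $\Pi_0P_v=0$. The $j$th components of both sides vanish. ∎

**Proposition 8.** *For every standard $E$, the projection $\Pi$ preserves each $H^j(E)$, and $H^1(\Gamma,C^\infty(E))=0$. In particular, $E$ has a smooth adapted connection.*

*Proof.* The first claim follows from Lemma 7 by induction on $j$, simultaneously for all $E$, using adapted connections of class $C^j$.

For each large $k$, a smooth cocycle equals $d_0u_k$ with $u_k\in H^k(E)$. We may take $\Pi u_k=0$. The difference of two such solutions is invariant and lies in $\ker\Pi$, so it vanishes. The common solution is smooth. ∎

## 7. Proof of Theorem A

### Quasi-affine actions are standard

Trivialize the tangent bundle of $B=H/\Lambda$ by right-invariant vector fields. The derivative of an affine action is then a linear representation of $D$ on $\mathfrak h$. So the action is standard: directly if $D=G$, and by (F2) if $D=\Gamma$.

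A quasi-affine action on $M\to B$ is associated with an action on a principal bundle $P\to B$ with compact structure group. The bundle $T^*B\otimes\operatorname{ad}P$ is standard, so Proposition 8 gives a smooth $\Gamma$-invariant connection on $P$. If $D=G$, apply this to a cocompact lattice and average over $G/\Gamma$.

The connection splits $TM$ equivariantly into the pullback of $TB$ and the vertical bundle. The action on the vertical bundle is isometric, so $TM$ is standard.

### Existence of a conjugacy for Γ

Put $E=T^*M\otimes T^*M\otimes TM$. Fix $k>d/2+2$ such that $H^m(TM)$ and $H^{m-1}(E)$ are tight for all $m\ge k$.

For small $u\in H^k(TM)$, set $h_u(x)=\exp_xu(x)$. Define $\Phi_s$ by
$$h_{\Phi_s(u)}=\rho'(s)\circ h_u\circ\rho(s)^{-1}.$$
These maps satisfy the relations of $\Gamma$. With $T(s)=\rho(s)_*$, we have
$$(\Phi_s(u)-T(s)u)(x)=N_s\big(x,u(\rho(s)^{-1}x)\big),$$
where $N_s(x,y)=\exp_x^{-1}\big(\rho'(s)\exp y\big)-D\rho(s)y$.

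The function $N_s$ is the sum of a fixed smooth function vanishing to second order at $y=0$ and a function that tends to zero in $C^{k+1}$ as $\rho'\to\rho$ in $C^{k+1}$. Only the *fixed* diffeomorphism $\rho(s)^{-1}$ is composed on the right, so no derivatives are lost.

By the standard product and composition estimates in $H^k$ [Pa, §9], the hypotheses of Proposition 2 hold if we choose first $r$ small and then $\rho'$ close to $\rho$ in $C^{k+1}$. Take $\mathcal W=H^k\cap\ker\Pi$. We obtain a small $u\in H^k$ with $\Pi u=0$ such that $h=h_u$ satisfies
$$h\rho(\gamma)=\rho'(\gamma)h\qquad(\gamma\in\Gamma).$$
By Sobolev embedding, $h$ is a $C^2$ diffeomorphism.

### Smoothness

Suppose $u\in H^m$ with $m\ge k$. We show that $u\in H^{m+1}$, using a smallness condition independent of $m$. The use of invariant connections in local rigidity goes back to Kanai [Ka].

Let $\nabla$ be a smooth adapted connection on $TM$, and put $\theta=h^*\nabla-\nabla\in H^{m-2}(E)$. The transformation law for Christoffel symbols gives
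$$\nabla^2u=(I+A)\theta+B,\tag{7}$$
where $A$ and $B$ are smooth functions of $(x,u,\nabla u)$, and $A$ vanishes when $u=\nabla u=0$. So $A,B\in H^{m-1}$. We may assume $\|A\|_\infty\le1/4$, since this only requires $u$ to be $C^1$-small.

The conjugacy equation gives
$$\rho(\gamma)^*\theta-\theta=h^*\big(\rho'(\gamma)^*\nabla-\nabla\big)\in H^{m-1}(E),\tag{8}$$
because pulling back a smooth tensor involves only first derivatives of $h$. This cocycle is a coboundary in $H^{m-1}(E)$. Hence $\theta=\theta_0+\theta_1$, with $\theta_0$ invariant and $\theta_1\in H^{m-1}$.

By Lemma 7, $\Pi\nabla^2u=\nabla^2\Pi u=0$. Applying $\Pi$ to (7) therefore gives
$$(I+\Pi A)\theta_0\in H^{m-1}.\tag{9}$$

We claim that $I+\Pi A$ is invertible on $H^{m-1}$. Use the equivalent norms
$$\|v\|_\delta^2=\sum_{i=0}^{m-1}\delta^{2i}\|\nabla^iv\|_{L^2}^2,\qquad0<\delta\le1.$$
By Lemma 7, $\Pi$ has norm at most one for each of them. Write $A=A_1+A_2$, where $A_1$ is smooth, $\|A_1\|_\infty\le1/2$, and $A_2$ is as small as we like in $H^{m-1}$.

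By the Leibniz rule, multiplication by $A_1$ has norm at most $1/2+O(\delta)$. By interpolation, $\|v\|_\delta$ is comparable to $\|v\|_{L^2}+\delta^{m-1}\|v\|_{H^{m-1}}$, uniformly in $\delta$. So multiplication by $A_2$ has norm at most $C_m\|A_2\|_{H^{m-1}}$, uniformly in $\delta$. Choosing first $A_2$ and then $\delta$ small gives $\|\Pi A\|<1$, which proves the claim.

The operator $I+\Pi A$ is also injective on $L^2$. So (9) gives $\theta_0\in H^{m-1}$, and then (7) gives $u\in H^{m+1}$. By induction, $h$ is smooth.

Finally, let $\rho'\to\rho$ in $C^\infty$. For each $m\ge k$, Proposition 2 eventually gives a fixed point in $H^m\cap\ker\Pi$ that tends to zero in $H^m$. By uniqueness in $H^k$, it equals $u$. So $h\to\mathrm{id}$ in $C^\infty$.

### Actions of G

Choose a cocompact lattice $\Gamma<G$. After a small smooth conjugation, we may assume $\rho'=\rho$ on $\Gamma$. Let $\iota,\iota':\mathfrak g\to\mathrm{Vect}(M)$ be the Lie algebra homomorphisms of the two actions, and put $\beta=\iota'-\iota$.

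The section $\beta$ is $C^1$-small. Indeed, in local coordinates, a vector field with flow $\phi_t$ equals $(\int_0^tD\phi_s\,ds)^{-1}(\phi_t-\mathrm{id})$ for a fixed small $t$.

Also, $\beta$ is a $\Gamma$-invariant section of the standard bundle $\mathfrak g^*\otimes TM$. By (6), it lies in a unitary representation of $G$. It is fixed by an $\mathbb R$-regular element, so by Moore's theorem it is $\rho(G)$-invariant. Differentiating gives $[\iota Y,\beta Y']=\beta[Y,Y']$.

Expanding $[\iota'Y,\iota'Y']=\iota'[Y,Y']$ now yields
$$\beta[Y,Y']=-[\beta Y,\beta Y'].$$
Since $\mathfrak g=[\mathfrak g,\mathfrak g]$, it follows that $\|\beta\|_{C^0}\le C\|\beta\|_{C^1}\|\beta\|_{C^0}$. Hence $\beta=0$ and $\rho'=\rho$. ∎

## 8. Proof of Theorem B

For a finite-dimensional $G$-module $V$, split
$$H^k(\mathbb T^d;V)=V\oplus H_0^k(\mathbb T^d;V)$$
into constants and functions of mean zero. Take Fourier coefficients and multiply by $|\xi|^k$. This identifies the complexified second summand with the module $T_k$ of the covariant system $\ell^2(\mathbb Z^d\setminus\{0\})$ over the unit sphere of $(\mathbb R^d)^*$.

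The dual module has no walls, since $\mathfrak p$ acts symmetrically. An ultrapower of a covariant system is again one, because it carries an equivariant representation of the continuous functions on the sphere. So by Lemmas 4 and 1, $H^k_0(\mathbb T^d;V)$ is tight for all large $k$.

An invariant element of $L^2(\mathbb T^d;V)$ takes values in $V^G$, by the proof of (6). All $\Gamma$-orbits in $\mathbb Z^d\setminus\{0\}$ are infinite by (F3), so such an element is constant.

Suppose $H^1(\Gamma,\mathbb R^d)=0$. Then $H^k(\mathbb T^d;\mathbb R^d)$ is tight for large $k$ and has no nonzero invariant vectors. As in §7, Proposition 2 gives a unique small conjugacy $h=\mathrm{id}+u$ with $u\in H^k$.

Use the flat connection, so that $\theta=(Dh)^{-1}D^2h$. Suppose $u\in H^m$ with $m\ge k$. By (8), the mean-zero part of $\theta$ has its coboundary in $H_0^{m-1}$. It therefore differs from an element of $H_0^{m-1}$ by an invariant element of mean zero, which vanishes. Thus $\theta\in H^{m-1}$ and $u\in H^{m+1}$. So $h$ is smooth, and $h\to\mathrm{id}$ in $C^\infty$ as before.

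Conversely, let $c$ be a cocycle in $\mathbb R^d$, and consider the actions $\rho_t(\gamma)x=\gamma x+tc(\gamma)$. If the linear action is locally rigid, then for small $t\neq0$ the action $\rho_t$ has a fixed point near $0$. Let $x\in\mathbb R^d$ be its small lift. For $s\in S$, the vector $sx+tc(s)-x$ is small and integral, hence zero. So $c$ is a coboundary. ∎
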